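\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cc}{\mathfrak c}
\newcommand{\mm}{\mathfrak m}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\La}{\Lambda}
\newcommand{\bL}{{\boldsymbol\Lambda}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

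\begin{document}

\title[Bethe Ansatz and Characteristic Cycles]
{Bethe Ansatz for Highest Weight Modules\\ and Characteristic Cycles\\ of Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the critical points of the master function of the Gaudin model for any simple Lie algebra and arbitrary complex highest weights, assuming no resonance at infinity. The answer is the Kazhdan--Lusztig formula for the dimension of the space of states, with Kazhdan--Lusztig polynomials replaced by local Euler obstructions of Schubert varieties of the Langlands dual group. We determine the spectrum of the Gaudin Hamiltonians with multiplicities. The eigenvalues missed by the Bethe ansatz come from the extra components of characteristic cycles. In particular, after generic factors are added, the Bethe ansatz for $sl_N$ is complete for all highest weights if and only if $N\leq 7$.
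\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra and $V=L_{\La_1}\otimes\dots\otimes L_{\La_n}$ a tensor product of irreducible highest weight modules. For distinct $z_1,\dots,z_n\in\C$, the Gaudin Hamiltonians
$$
K_s=\sum_{j\neq s}\frac{\Omega^{(s,j)}}{z_s-z_j},\qquad s=1,\dots,n,
$$
where $\Omega$ is the Casimir tensor, commute and act on the space $\Sing V[\La_\infty]$ of singular vectors of a given weight $\La_\infty$.

The Bethe ansatz assigns an eigenvector to each critical point of a master function $\Phi$, see \cite{SV, RV, FFR}. Varchenko \cite{V1} proved, for arbitrary complex highest weights, that these vectors are orthogonal and that their norms are the Hessians of $\ln\Phi$. So the Bethe vectors form a basis if $\Phi$ has $\dim\Sing V[\La_\infty]$ orbits of non-degenerate critical points. This leaves the question of how many critical points there are.

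For finite-dimensional modules the question was studied in \cite{RV, ScV} for $sl_2$ and in \cite{MV1, MTV} for $sl_N$. For such modules and any $\g$, the spectrum is described by opers in \cite{Ry}. An example in \cite{MV2} shows that an exact count must allow the coordinates of a critical point to collide. For general highest weights the dimension is given by Kazhdan--Lusztig polynomials, and the only general results we know are the upper bounds of \cite{V1, V2}.

\bigskip

In this paper we find the number of critical points for arbitrary highest weights. In general it is smaller than the dimension.

We regard $\Phi$ as a function of the polynomials whose roots are its variables. We count the intersections of the closure of the graph of $d\ln\Phi$ with the zero section. A weight $\La$ determines a Schubert variety $X_w$ of a reductive subgroup of the Langlands dual group, and Verma modules $M_{\La_v}$, $v\leq w$. Put
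$$
E_\La=\sum_{v\leq w}(-1)^{\ell(w)-\ell(v)}\,\Eu_{X_w}(v)\,[M_{\La_v}],
$$
where $\Eu$ is the local Euler obstruction. With the Kazhdan--Lusztig numbers $P_{v,w}(1)$ in place of $\Eu_{X_w}(v)$, this would be the class of $L_\La$. We show (Theorem \ref{main}) that for every $z$ the number of critical points is the coefficient of $e^{\La_\infty}$ in
$$
\prod_{\al>0}(1-e^{-\al})\ \prod_{s=1}^n\ch E_{\La_s}.
$$
The only assumption is the separation condition of \cite{MV1}, which holds for instance if $\La_\infty$ is dominant integral or generic. If sufficiently many weights are generic, then no collisions occur and all critical points are non-degenerate.

The difference between $[L_\La]$ and $E_\La$ is measured by the characteristic cycle of the intersection cohomology complex of $X_w$. We show (Theorem \ref{spectrum}) that each component of this cycle contributes to the spectrum of the Hamiltonians the critical points of its own master function, repeated with the multiplicity of the component.

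Thus, for a regular weight, completeness of the Bethe ansatz in the presence of generic factors is equivalent to irreducibility of a characteristic cycle. For $sl_N$ this irreducibility was conjectured by Kazhdan and Lusztig \cite{KL2}. By Kashiwara and Saito \cite{KS} it holds exactly for $N\leq7$. For $so_5$ the Bethe ansatz already misses an eigenvalue in a model with five Bethe roots, for all $z$.

\bigskip

The main step is local. We perturb a highest weight and count the solutions of the Bethe equations whose roots fall into the marked point as the perturbation disappears. We match these solutions with the branches of a degeneration of Lagrangian varieties, whose limit is known by a theorem of Ginzburg \cite{Gi}.

The matching uses Miura opers. Their relation to the Bethe equations is due to \cite{FFR, F}. Their relation, at a fixed residue, to conormal varieties of Schubert cells is due to Frenkel and Gaitsgory \cite{FG}. Lemmas \ref{miura}--\ref{apparent} and \ref{flag} are versions of facts from those papers, and we prove them in the form we need. The estimate at infinity comes from \cite{ScV, MV1}. We do not treat Kac--Moody algebras, and we make no claim about Jordan blocks of the Hamiltonians.

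\bigskip

Section 2 recalls characteristic cycles and defines $E_\La$. Section 3 states the count and the local theorem behind it. These are proved in Sections 5 and 4, respectively. Section 6 applies them to the Gaudin model.

\section{Weights and Schubert Varieties}

\subsection{The dual group}
Let $\h\subset\g$ be a Cartan subalgebra, $\al_1,\dots,\al_r$ the simple roots, $H_1,\dots,H_r$ the coroots, $W$ the Weyl group, $\rho$ the half sum of positive roots, and $(\,,)$ an invariant form. We write $\gamma\geq0$ if $\gamma\in\sum\mathbb Z_{\geq0}\al_i$. Define $\kappa\in\h^*$ by $(\kappa,\al_i)=1$ for all $i$. Put $\mathcal R=\prod_{\al>0}(1-e^{-\al})$.

The Langlands dual algebra $\g^\vee$ has Cartan subalgebra $\h^*$ and generators $e_i,f_i$ with $[e_i,f_i]=\al_i$ and $[\xi,e_i]=\langle\xi,H_i\rangle e_i$. Let $G$ be its simply connected group and $T$ the maximal torus. Let $\uu$ and $\uu^+$ be generated by the $f_i$ and the $e_i$, respectively, and let $U,U^+$ be their groups. Put $\bb=\h^*\oplus\uu$, $\bb^+=\h^*\oplus\uu^+$, $B=TU$, and $f=\sum f_i$.

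For $\sigma\in\h^*$, a subscript $j$ on $\g^\vee,\bb,\uu$ denotes the eigenspace of $\ad\sigma$ with eigenvalue $j$. Let $G_\sigma\subset G$ be the connected reductive subgroup with Lie algebra $\oplus_{j\in\mathbb Z}\,\g^\vee_j$. Put $B_\sigma=B\cap G_\sigma$ and $U_\sigma=U\cap G_\sigma$, with Lie algebras $\bb_\sigma,\uu_\sigma$. The Weyl group $W_\sigma$ of $G_\sigma$ is the integral Weyl group of $\sigma$. Lengths and the Bruhat order refer to $W_\sigma$.

\subsection{The Schubert variety of a weight}\label{weight}
Let $\La\in\h^*$. The orbit of $\La+\rho$ under its integral Weyl group contains a unique {\it antidominant} element $\sigma$. This means that $\ad\sigma$ has no positive integer eigenvalue on $\uu^+$. Then $\uu_\sigma=\oplus_{j\in\mathbb Z_{\geq0}}\uu_j$.

For $v\in W_\sigma$ put $\La_v=v^{-1}\sigma-\rho$. Let $C_v=B_\sigma vB_\sigma/B_\sigma$ be the Schubert cell in $\mathcal B=G_\sigma/B_\sigma$, and $X_v$ its closure. If $v\leq v'$, then $\La_v\leq\La_{v'}$.

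The stabilizer $W^0$ of $\sigma$ in $W_\sigma$ is generated by simple reflections of $W_\sigma$. Call $v$ {\it minimal} if it is the shortest element of $W^0v$. We have $\La=\La_w$ for a unique minimal $w$.

\subsection{Characteristic cycles}
The local Euler obstructions $\Eu_X$ of the irreducible closed subvarieties $X$ of a smooth variety $Y$ form a basis of the constructible functions \cite{M}. We have $\Eu_X=1$ at smooth points of $X$. The characteristic cycle is the additive map which sends $(-1)^{\dim X}\Eu_X$ to the conormal variety of $X$, see \cite{D}.

\begin{theorem}[\cite{Gi}, Theorem 3.2]\label{ginz}
Let $C\subset Y$ be a smooth irreducible locally closed subvariety. Let $\phi$ be a regular function on $Y$ with $C=\overline C\smallsetminus\{\phi=0\}$. Take the closure in $T^*Y\times\C$ of the family $T^*_CY+\ep\,d\ln\phi$, $\ep\neq0$. Then its fiber at $\ep=0$, as a cycle, is the characteristic cycle of $(-1)^{\dim C}1_C$.
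\end{theorem}

Let $\mathrm{ic}_w$ be the function of Euler characteristics of stalks of the perverse intersection cohomology complex of $X_w$. Write
\begin{equation}\label{cc}
\begin{aligned}
(-1)^{\ell(w)}1_{C_w}&=\sum_{v\leq w}a_{v,w}\,(-1)^{\ell(v)}\Eu_{X_v},\\
\mathrm{ic}_w&=\sum_{v\leq w}m_{v,w}\,(-1)^{\ell(v)}\Eu_{X_v}.
\end{aligned}
\end{equation}
The coefficients are multiplicities in characteristic cycles of perverse sheaves. They are non-negative, and $a_{w,w}=m_{w,w}=1$.

\subsection{The classes $E_\La$}
Map the $B_\sigma$-invariant constructible functions on $\mathcal B$ to the Grothendieck group of the category $\mathcal O$ of $\g$ by $(-1)^{\ell(v)}1_{C_v}\mapsto[M_{\La_v}]$. The Kazhdan--Lusztig theorem says that $\mathrm{ic}_w\mapsto[L_{\La_w}]$ for minimal $w$, see \cite{KL1, BB, BK}, and \cite{So} for arbitrary $\sigma$.

For minimal $w$, the image of $(-1)^{\ell(w)}\Eu_{X_w}$ is the class $E_{\La_w}$ of the Introduction. For other $w$ the image is zero. Indeed, then $sw<w$ for a simple reflection $s\in W^0$, and $X_w$ is stable under the corresponding parabolic subgroup. So the terms of $v$ and $sv$ cancel.

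For minimal $v,w$ put $a(\La_w,\La_v)=a_{v,w}$ and $m(\La_w,\La_v)=m_{v,w}$. Put $a=m=0$ for all other pairs of weights. Then \eqref{cc} gives the unitriangular relations
\begin{equation}\label{triang}
[M_\La]=\sum_{\La'\leq\La}a(\La,\La')\,E_{\La'},\qquad
[L_\La]=\sum_{\La'\leq\La}m(\La,\La')\,E_{\La'}.
\end{equation}
We call $\La$ {\it microlocally irreducible} if $[L_\La]=E_\La$. For regular $\La+\rho$ this means that the characteristic cycle of $\mathrm{ic}_w$ is irreducible. The property holds whenever $X_w$ is smooth, in particular for dominant integral $\La$.

\section{Master Function, Critical Points}

\subsection{Master function}
Fix weights $\bL=(\La_1,\dots,\La_n)$, distinct points $z_1,\dots,z_n$, and $\beta=\sum k_i\al_i\geq0$. Put $k=\sum k_i$ and $\La_\infty=\sum\La_s-\beta$. Take variables $t_1,\dots,t_k$ with colors $c(a)$, the color $i$ occurring $k_i$ times. The master function \cite{SV} is
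$$
\Phi=\prod_{s<j}(z_s-z_j)^{(\La_s,\La_j)}\prod_{a,s}(t_a-z_s)^{-(\La_s,\al_{c(a)})}
\prod_{a<b}(t_a-t_b)^{(\al_{c(a)},\al_{c(b)})}.
$$
Let $\PP_\beta\cong\C^k$ be the space of tuples $y=(y_1,\dots,y_r)$ of monic polynomials in $x$ with $\deg y_i=k_i$. We put $y_i=\prod_{c(a)=i}(x-t_a)$ and call the $t_a$ the {\it roots} of $y$. The {\it weight} of a set $I$ of roots is $\sum_{a\in I}\al_{c(a)}$. The form $d\ln\Phi$ is regular on the set $\PP^\circ_\beta$ where the roots are distinct and differ from all $z_s$.

Following \cite{MV1}, we call the data {\it separating} if
$$
2(\La_\infty+\rho,\gamma)+(\gamma,\gamma)\neq0\qquad\text{for all}\quad 0<\gamma\leq\beta.
$$
We call $\La_s$ {\it non-resonant} if $2(\La_s+\rho,\gamma)\neq(\gamma,\gamma)$ for the same $\gamma$.

\subsection{The number of critical points}
Let $\Gamma\subset T^*\PP_\beta$ be the closure of the graph of $d\ln\Phi$ over $\PP_\beta^\circ$. A {\it critical point} is a point $y\in\PP_\beta$ at which $\Gamma$ meets the zero section. It is {\it ordinary} if $y\in\PP_\beta^\circ$.

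The {\it multiplicity} of an isolated critical point is the intersection multiplicity, a positive integer. Ordinary critical points are the orbits of solutions of the Bethe equations, and their multiplicities are the Milnor numbers. For $\beta=0$ there is one critical point. If $\beta\not\geq0$, we agree that there are none.

\begin{theorem}\label{main}
Let $z_1,\dots,z_n$ be any distinct points.
\begin{enumerate}
\item[(i)] For separating data, the critical points are finite in number. The sum of their multiplicities is the coefficient of $e^{\La_\infty}$ in $\mathcal R\,\prod_s\ch E_{\La_s}$.
\item[(ii)] Let $\max_ik_i\leq d\leq n$. Fix $n-d$ of the weights arbitrarily. If the other $d$ weights lie in a suitable dense Zariski open set, then all critical points are ordinary and non-degenerate.
\end{enumerate}
\end{theorem}

The theorem is proved in Section \ref{global}. We write $\Crit(\bL)$ for the zero-cycle of critical points with multiplicities.

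\subsection{Roots falling into a marked point}\label{falling}
Take one marked point $z=0$ with weight $\La+\ep\kappa$, and roots of total weight $\gamma$. Let $\boldsymbol\Gamma_{\La,\gamma}\subset T^*\PP_\gamma\times\C$ be the closure of the family of graphs of $d\ln\Phi$ over $\PP^\circ_\gamma$. Let $o\in\PP_\gamma$ be the tuple all of whose roots are zero. Denote by $\nu(\La,\gamma)\geq0$ the multiplicity of the cotangent space $T^*_o\PP_\gamma$ in the fiber of $\boldsymbol\Gamma_{\La,\gamma}$ at $\ep=0$.

\begin{theorem}\label{local}
For all $\La\in\h^*$ and $\gamma\geq0$, we have $\nu(\La,\gamma)=a(\La,\La-\gamma)$.
\end{theorem}

\section{Proof of Theorem \ref{local}}

We express both multiplicities as numbers of arcs and construct a bijection between the two sets of arcs.

\subsection{Arcs}
Put $\OO=\cup_N\,\C[[\ep^{1/N}]]$ and let $\K$ be its fraction field. Each computation takes place over one of the rings $\C[[\ep^{1/N}]]$, and $\OO[[x]]$ is understood accordingly. An {\it arc} in a space with a function $\ep$ is an $\OO$-point at which this function takes the value $\ep\in\OO$.

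\begin{lemma}\label{arcs}
Let $Y$ be a smooth variety with a function $\ep$. Let $\mathcal Z^\circ\subset\{\ep\neq0\}$ be a smooth irreducible locally closed subvariety with closure $\mathcal Z$. Let $Z\subset\{\ep=0\}$ be irreducible of dimension $\dim\mathcal Z-1$, with multiplicity $\nu\geq0$ in the divisor of $\ep$ on $\mathcal Z$. Let $p$ be a general point of $Z$. Then every smooth formal germ $S$ at $p$ with $T_pS\oplus T_pZ=T_pY$ contains exactly $\nu$ arcs which lie in $\mathcal Z^\circ$ over $\K$.
\end{lemma}

\begin{proof}
Let $q$ run over the preimages of $p$ in the normalization of $\mathcal Z$. As $p$ is general, $q$ is a smooth point. Near $q$ the preimage of $Z$ is a smooth divisor $\{s=0\}$, \'etale over $Z$, whose complement lies in $\mathcal Z^\circ$. Moreover $\ep$ is $s^{e_q}$ times a unit, and $\sum e_q=\nu$. The equations of $S$ together with $s$ are coordinates at $q$. So the preimage of $S$ at $q$ is a formal disc with coordinate $s$, and it contains $e_q$ arcs.
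\end{proof}

\subsection{Miura operators}
Put $\theta=x\,d/dx$ and $D_\xi=\theta+f-\xi$ for an $\h^*$-valued $\xi(x)$. Fix a graded complement $\mathfrak s$ of $[f,\uu^+]$ in $\bb^+$. We use the following standard facts \cite{Ko, DS}.

The map $\ad f$ is injective on $\uu^+$, and all elements of $f+\bb^+$ are regular. Over any differential $\C$-algebra, an operator in $\theta+f+\bb^+$ is conjugate, by a unique element of $U^+$, to a unique operator in $\theta+f+\mathfrak s$. Both are given by differential polynomials. We write $\theta+f+\Op(\xi)$ for this form of $D_\xi$. If $\xi=\sum_{j\geq0}\xi_jx^j$, then $\Op(\xi)(0)$ is the class of $\xi_0$ under an isomorphism $\h^*/W\cong\mathfrak s$.

\begin{lemma}\label{miura}
For $j\geq1$, the coefficient of $x^j$ in $\Op(\xi)$ is $\mathcal L_j(\xi_0)\,\xi_j$ plus a polynomial in $\xi_0,\dots,\xi_{j-1}$. The linear map $\mathcal L_j(\xi_0):\h^*\to\mathfrak s$ is invertible if $j$ is not an eigenvalue of $\ad\xi_0$ on $\uu^+$.
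\end{lemma}

\begin{proof}
The first claim follows from homogeneity under scaling of $x$. Let $\zeta\neq0$ lie in the kernel. Then $x^j\zeta$ is an infinitesimal gauge transformation of $D_{\xi_0}$. So $\zeta=(j+\ad f-\ad\xi_0)\,q$ with $0\neq q\in\uu^+$. The component of $q$ of greatest height is killed by $j-\ad\xi_0$. Finally, $\dim\mathfrak s=r$.
\end{proof}

From now on $R$ is a complete Noetherian local $\C$-algebra with maximal ideal $\mm$ and residue field $\C$.

\begin{lemma}\label{normal}
Let $\sigma\in\h^*$ be arbitrary. There are a regular nilpotent element $\bar A\in\uu_0$ of $\g^\vee_0$ and complements $\cc_j$ of $[\bar A,\uu_j]$ in $\uu_j$, $j\geq1$, with the following property. For $\xi\in\h^*\otimes R[[x]]$ with $\xi_0=\sigma+\delta$, $\delta\in\h^*\otimes\mm$, we have
$$
D_\xi=b(x)\Big(\theta-\sigma-\sum_{j\geq0}x^jA_j\Big)b(x)^{-1},\qquad b\in B(R[[x]]).
$$
Here $A_0\in\delta+\uu_0\otimes R$ equals $\bar A$ at $\delta=0$, and $A_j\in\cc_j\otimes R$ for $j\geq1$. Both $A_j$ and $b \bmod x^{j+1}$ are universal polynomials in $\xi_1,\dots,\xi_j$ with coefficients that are power series in $\delta$. At $\delta=0$ and for $j\geq1$, $A_j$ is the sum of a surjective linear function of $\xi_j$ and a polynomial in $\xi_1,\dots,\xi_{j-1}$.
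\end{lemma}

\begin{proof}
Conjugate $\xi_0-f$ by $U(R)$ to remove, height by height, the root components on which $\ad\sigma\neq0$. This gives $\sigma+A_0$. Since $\sigma-f$ is regular, $\bar A$ is regular in $\g_0^\vee$.

Conjugation by $\exp(x^jb_j)$, $b_j\in\bb\otimes R$, changes the coefficient of $x^j$ by $\pm(j-\ad(\sigma+A_0))b_j$. Modulo $\mm$, the space $\cc_j$ is a complement of the image of this operator in $\bb$. So a unique $b_j$ in a fixed complement of the kernel brings the coefficient into $\cc_j\otimes R$.

For surjectivity we need $\h^*+(j-\ad(\sigma-f))\bb=\bb$. A functional killing the left side is given by some $q\in\uu^+$ with $(j+\ad(\sigma-f))q\in\uu\cap\bb^+=0$. The component of $q$ of least height then commutes with $f$. Hence $q=0$.
\end{proof}

We put $A=\sum A_j$ and $\cc=\oplus\cc_j$.

\subsection{The Bethe equations}
Say that an $\h^*$-valued $u$ has an {\it apparent} pole at $t$ if $d/dx+f-u$ is conjugate under $U^+(\K((x-t)))$ to an operator with no pole at $t$. We have
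$$
x\cdot x^\rho\,(d/dx+f-u)\,x^{-\rho}=D_{\rho+xu}.
$$
So a pole at $t\neq0$ is apparent if and only if $\Op(\rho+xu)$ is regular at $t$.

\begin{lemma}\label{apparent}
Let $u=-\gamma/(x-t)+q(x)$ with $\gamma>0$ and $q$ regular at $t$. If $\gamma=\al_i$, the pole is apparent if and only if $(q(t),\al_i)=0$. If $\gamma$ is not a simple root and the pole is apparent, then a finite jet of $q$ at $t$ lies in a complex subvariety of codimension at least two, depending only on $\gamma$.
\end{lemma}

\begin{proof}
We may take $t=0$. A pole-free operator is transformed by the last formula into $\theta+f-\rho+O(x)$. So if the pole is apparent, then $\sigma=\rho-\gamma$ equals $w'\rho$ for some $w'\in W$. Apply Lemma \ref{normal} with $\delta=0$, where its formulas are polynomial and so valid over $\K$. Here $A_0=0$ and $\dim\cc=\ell(w')$.

In the adjoint representation our operator has a basis of Laurent series solutions. Hence so does $\theta-A$. Since $A$ is nilpotent, $A=0$. By Lemma \ref{normal} this condition on $q$ is irreducible of codimension $\ell(w')$. We have $\ell(w')=1$ only if $\gamma$ is a simple root.

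For $\gamma=\al_i$, conjugation by $\exp(-e_i/x)$ turns $d/dx+f-u$ into $d/dx+f-q-\langle q,H_i\rangle e_i/x$. So the hypersurface $A=0$ contains the hyperplane $(q(0),\al_i)=0$, and they coincide.
\end{proof}

Now fix $\La$ and $\gamma=\sum k_i\al_i>0$, and put $k=\sum k_i$. The case $\gamma=0$ of Theorem \ref{local} is trivial. For $h\in\h^*[[x]]$ and $y\in\PP_\gamma(\OO)$ reducing to $o$, put
\begin{equation}\label{xi}
u=\frac{\La+\ep\kappa}{x}-\sum_i\al_i\frac{y_i'}{y_i}+h,\qquad \xi_y=\rho+xu.
\end{equation}
Let $\mathcal S(h)$ be the set of such $y$ with all $y_i(0)\neq0$ and $\Op(\xi_y)\in\mathfrak s\otimes\OO[[x]]$. By Weierstrass division, the last condition says that $u$ has apparent poles at all roots of $y$.

\begin{lemma}\label{count}
If a sufficiently long finite jet of $h$ is general, then $|\mathcal S(h)|=\nu(\La,\gamma)$.
\end{lemma}

\begin{proof}
We first show that every $y\in\mathcal S(h)$ has distinct roots. Let $J$ exceed the orders of the jets in Lemma \ref{apparent} for all weights $\leq\gamma$. Consider complex triples $(\ep,y,\bar h)$, where $\ep\neq0$, the roots of $y$ are non-zero and not all distinct, and $\bar h\in\h^*[x]$ has degree $<Jk$. Let $\mathcal D$ be the set of triples for which $u$ satisfies the conditions of Lemma \ref{apparent} at all roots.

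If there are $l$ different roots, these conditions have codimension at least $l+1$ in $\bar h$, by Hermite interpolation. So $\dim\mathcal D\leq rJk$, and the closure of $\mathcal D$ meets $\{\ep=0\}$ in smaller dimension. Thus the closure does not contain $(0,o,h\bmod x^{Jk})$ for general $h$. But an element of $\mathcal S(h)$ with a repeated root gives a $\K$-point $(\ep,y,h\bmod(y_1\cdots y_r)^J)$ of $\mathcal D$ with exactly this limit.

By Lemma \ref{apparent}, $\mathcal S(h)$ therefore consists of the arcs $y$ with distinct non-zero roots for which
$$
d\ln\Phi=d\psi,\qquad \psi(y)=\sum_a\int_0^{t_a}(h(x),\al_{c(a)})\,dx.
$$
Power sums of roots are coordinates on $\PP_\gamma$, so $d\psi(o)$ is a general point of $T_o^*\PP_\gamma$. Apply Lemma \ref{arcs} to $\boldsymbol\Gamma_{\La,\gamma}$, taking for $S$ the product of the graph of $d\psi$ and the $\ep$-line.
\end{proof}

\subsection{Operators attached to flags}
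Let $\sigma,w$ be attached to $\La$ as in Section \ref{weight}. A {\it triple} over $R$ consists of $\ep\in\mm$, a series $\eta\in\h^*\otimes R[[x]]$ with
$$
\eta(0)=\sigma+\delta,\qquad\delta=\ep\,w\kappa,
$$
and a flag $F=gB_\sigma\in\mathcal B(R)$. Let $b$ and $A$ be given by Lemma \ref{normal} for $\eta$. We call $F$ {\it fixed} if $A\in\Ad_g\bb$. Since $\sigma$ is antidominant, Lemma \ref{miura} shows that, for given $\ep$, the map $\eta\mapsto\Op(\eta)$ is a bijection onto the series whose constant term is the class of $\sigma+\delta$.

Conjugation by $x^\sigma$ is well defined on $G_\sigma$. Let $\varpi_i$ be the fundamental weights of $G$, so that $\varpi_i(\al_j)=\delta_{ij}$. Let $\Delta_i$ be the regular function on $G$ with $\Delta_i(u^+\tau u^-)=\varpi_i(\tau)^{-1}$ on $U^+TU$. The cell $U^+B$ is the set where all $\Delta_i\neq0$. Put
$$
\Psi=b(x)\,x^\sigma gx^{-\sigma},\qquad Y_i=\Delta_i(\Psi)\in R((x)).
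$$
Up to a factor in $R^\times$, the series $Y_i$ depends only on the triple. Define integers $d_i(v)$ by $\sigma-v^{-1}\sigma=\sum d_i(v)\al_i$.

\begin{lemma}\label{flag}
Let $R'=R$, or let $R=\OO$ and $R'=\K$. Suppose that $F$ is fixed and $F\in C_v(R')$. Then $Y_i\in x^{d_i(v)}R'[[x]]^\times$. The series
$$
\xi=\sigma+v^{-1}\delta-\sum_i\al_i\,\theta Y_i/Y_i
$$
satisfies $\xi(0)=v^{-1}(\sigma+\delta)$ and $\Op(\xi)=\Op(\eta)$. The triple is determined by $\ep$ and $\xi$.
\end{lemma}

\begin{proof}
Over $R'$ take $g=g_1\dot v$ with $g_1\in U_\sigma$. Then $g_1(x)=x^\sigma g_1x^{-\sigma}$ is polynomial in $x$, and
$$
Y_i=x^{d_i(v)}\Delta_i\big(b(x)g_1(x)\dot v\big).
$$
The flag $g_1(0)\dot vB$ is fixed by $\sigma$ and by $A_0$. So $b(0)g_1(0)\dot vB$ is fixed by $f-\eta(0)$. If a flag in $U^+v'B/B$ is fixed by an element of $f+\bb^+$, then all $f_i$ lie in $\Ad_{v'}\bb$, and hence $v'=1$. This proves the claims on $Y_i$ and $\xi(0)$.

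We have $D_\eta=\Psi(\theta-\sigma-A')\Psi^{-1}$, where $A'=\Ad_{x^\sigma}\Ad_g^{-1}A$ takes values in $v^{-1}\delta+\uu$. Write $\Psi=u^+\tau u^-$. The operator $(u^+)^{-1}D_\eta u^+$ lies both in $\theta+f+\bb^+$ and in $\theta-\xi+\uu$. So it equals $D_\xi$, and $\Op(\xi)=\Op(\eta)$.

Thus $\ep$ and $\xi$ determine $\eta$. They determine $u^+$ because the gauge action is free. So they determine $x^\sigma gx^{-\sigma}B=b^{-1}u^+B$, and hence $F$.
\end{proof}

Consider any triple whose flag is fixed modulo $\mm$. Then $Y_i\neq0$ modulo $\mm$. By Weierstrass preparation, $Y_i$ is the product of a power of $x$, a distinguished polynomial, and a unique $Q_i\in R[[x]]^\times$. The {\it field} of the triple is
$$
h=-\sum_i\al_i\,Q_i'/Q_i\ \in\ \h^*\otimes R[[x]].
$$

\subsection{A transversal germ}
Let $\mathcal N$ be the smooth variety of all $(\ep,A,F)$ with $A\in\ep\,w\kappa+\uu_\sigma$ and $F=gB_\sigma\in\mathcal B$. Define subvarieties
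\begin{align*}
\mathcal Z^\circ&=\{\ep\neq0,\ F\in C_w,\ A\in\Ad_g\bb\},\\
Z_v&=\{\ep=0,\ F\in C_v,\ A\in\Ad_g\bb\}.
\end{align*}
The variety $Z_v$ is the conormal bundle of $C_v$, of dimension $\dim\uu_\sigma$. For $\ep\neq0$ we have $A=\Ad_{g_1}(\ep\,w\kappa)$ with a unique $g_1\in U_\sigma$, and $g_1wB_\sigma$ is the only fixed flag in $C_w$. So $\mathcal Z^\circ\cong\C^\times\times U_\sigma$.

\begin{lemma}\label{limit}
The multiplicity of $Z_v$ in the divisor of $\ep$ on the closure of $\mathcal Z^\circ$ is $a_{v,w}$.
\end{lemma}

\begin{proof}
Pull back from $\mathcal B$ to $G_\sigma$. Regard $A$ as a covector at $g$, using right translation and the invariant form. Take the irreducible $G_\sigma$-module with lowest weight $\chi=-\sum\varpi_i=-(\kappa,\cdot)$. Let $\phi$ be its matrix coefficient between the weights $\chi$ and $w\chi$. Since $\chi$ is regular, $\phi$ vanishes on the closure of $C=B_\sigma wB_\sigma$ exactly along the boundary.

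On $C$ the function $\phi$ transforms by $w\chi$ on the left and by $\chi$ on the right. So $T^*_CG_\sigma-\ep\,d\ln\phi$ is given by $A\in\ep\,w\kappa+\uu_\sigma$ and $\Ad_g^{-1}A\in\ep\kappa+\uu_\sigma$. This is the pull-back of $\mathcal Z^\circ$. Apply Theorem \ref{ginz}.
\end{proof}

Let $\Pi$ send a triple $(\ep,\eta,F)$ to $(\ep,A,F)\in\mathcal N$.

\begin{lemma}\label{germ}
Let $v$ be minimal. There is a triple $p$ over $\C$ such that $\Pi(p)$ is a general point of $Z_v$ and any prescribed finite jet of its field $h$ is general. The deformations of $p$ with the same field $h$ form a smooth formal germ $S$. The map $\Pi$ embeds $S$ in $\mathcal N$, with tangent space complementary to that of $Z_v$.
\end{lemma}

\begin{proof}
{\it Step 1.} By Lemma \ref{normal}, $\Pi$ is a submersion onto the smooth formal subvariety $\mathcal N'\subset\mathcal N$ given by $A\in A_0(\ep)+\cc$. We have $[\bb_0,\bar A]=\uu_0$ and $[\uu_j,\bar A]+\cc_j=\uu_j$. By induction on $j$, we get $[\bb_\sigma,A]+\cc=\uu_\sigma$ for all $A\in\bar A+\cc$. In the same way, every element of $\uu_\sigma$ whose component in $\uu_0$ is regular in $\g_0^\vee$ is $B_\sigma$-conjugate to an element of $\bar A+\cc$.

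The variety $Z_v$ is $B_\sigma$-stable, so it is transversal to $\mathcal N'$. It meets $\mathcal N'$ if and only if $\uu_0\subset\Ad_v\uu$, that is, if and only if $v$ is minimal. In this case $Z_v\cap\mathcal N'$ is smooth of dimension $\dim\cc$, and its $B_\sigma$-translates fill a dense open subset of $Z_v$. The set of points allowed in Lemma \ref{arcs} can be taken $B_\sigma$-stable, so it meets $\mathcal N'$.

{\it Step 2.} Put $\mathcal M=\Pi^{-1}(Z_v)$. On $\mathcal M$, Lemma \ref{flag} gives $\xi=v^{-1}\sigma+xh$. It also shows that $h$ is injective on $R$-points of $\mathcal M$, in particular on tangent vectors.

Take $J$ so large that $\uu_j=0$ and $\mathcal L_j(v^{-1}\sigma)$ is invertible for $j>J$. Forgetting the $\eta_j$ with $j>J$ turns $\mathcal M$ into a variety $\mathcal M_J$. This is the fiber product of $Z_v\cap\mathcal N'\to\cc$ with a surjective submersion $(\h^*)^J\to\cc$. So it is smooth of dimension $rJ$.

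By the formula for $Y_i$, the coefficients $\xi_1,\dots,\xi_J$ define a morphism $\mathcal M_J\to(\h^*)^J$. For $j>J$, the equation $\Op(\xi)=\Op(\eta)$ and Lemma \ref{miura} express each of $\xi_j,\eta_j$ through the other and lower coefficients. Hence a tangent vector killed by this morphism extends to a tangent vector of $\mathcal M$ killed by $dh$, and must vanish. So the morphism is \'etale, and $dh:T_p\mathcal M\to\h^*[[x]]$ is bijective for every $p$. As $J$ is arbitrarily large, we can choose $p$ as required.

{\it Step 3.} Let $\mathcal T$ be the tangent space to the set of all triples at $p$, and $\mathcal T_0$ the kernel of $dh$. By Step 2, $\mathcal T=\mathcal T_0\oplus T_p\mathcal M$. By Step 1, $d\Pi$ maps $\mathcal T_0$ isomorphically onto a complement of the tangent space of $Z_v$.

For Artinian $R$, coordinates identify the deformations of $p$ with $\mm\otimes\mathcal T$. Let $\pi:\mathcal T\to\mathcal T_0$ be the projection. The map $(\pi,h)$ has bijective differential. By induction on the length of $R$, it is bijective on deformations over $R$. So $\pi$ identifies $S$ with the formal neighborhood of zero in $\mathcal T_0$.
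\end{proof}

\subsection{The bijection}
Let $h$ be arbitrary and $y\in\mathcal S(h)$. We have $\xi_y(0)=w^{-1}(\sigma+\delta)$. So $\Op(\xi_y)=\Op(\eta)$ for a unique $\eta$ over $\OO$ with $\eta(0)=\sigma+\delta$. Let $F$ be the fixed flag in $C_w(\K)$. Since $\mathcal B$ is projective, $F\in\mathcal B(\OO)$, and we obtain a triple over $\OO$.

The series $\xi$ of Lemma \ref{flag} has the same constant term and the same $\Op$ as $\xi_y$. The operator $\ad(\La+\rho+\ep\kappa)$ has no integer eigenvalue on $\uu^+\otimes\K$. Hence $\xi=\xi_y$ by Lemma \ref{miura}. This means that
\begin{equation}\label{Y}
Y_i=c_i\,x^{d_i(w)}\,y_i\,Q_i,\qquad c_i\in\K^\times,
\end{equation}
where the $Q_i\in1+x\C[[x]]$ are defined by $h=-\sum\al_iQ_i'/Q_i$.

The reduction of the triple has a fixed flag in some cell $C_v$. By Step 1 above, $v$ is minimal. By Lemma \ref{flag}, the reduction of $Y_i$ is non-zero of order $d_i(v)$. So $c_i\in\OO^\times$, the field of the triple is $h$, and $d_i(v)=d_i(w)+k_i$. The last equation says that $\La_v=\La-\gamma$.

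If no minimal $v$ satisfies this equation, then $\mathcal S(h)$ is empty, and both sides of Theorem \ref{local} are zero. Otherwise such $v$ is unique. Take $p,h,S$ from Lemma \ref{germ}. The reduction of our triple lies in $\mathcal M$ and has field $h$, so it is $p$. Thus $y$ gives an arc of $S$ lying in $\mathcal Z^\circ$ over $\K$. By \eqref{Y}, the arc determines $y$.

Conversely, take any such arc. Apply Lemma \ref{flag} over $\K$ and over $\C$. Weierstrass preparation gives \eqref{Y} with distinguished polynomials $y_i$ of degrees $k_i$ and with $y_i(0)\neq0$. Then $\xi=\xi_y$, and $\Op(\xi_y)=\Op(\eta)$ has coefficients in $\OO[[x]]$. So $y\in\mathcal S(h)$, and the two constructions are mutually inverse.

Lemmas \ref{arcs} and \ref{limit} now give $|\mathcal S(h)|=a_{v,w}$. Lemma \ref{count} gives $|\mathcal S(h)|=\nu(\La,\gamma)$. \hfill$\square$

\section{Proof of Theorem \ref{main}}\label{global}

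\subsection{Limits of critical points}
Let $I$ be a set of roots of $y\in\PP_\beta$, none of which equals a root outside $I$. Near $y$, factorization of polynomials splits $\PP_\beta$ into a product. So $\sum_{a\in I}\partial_{t_a}$ and $\sum_{a\in I}t_a\partial_{t_a}$ are holomorphic vector fields near $y$. If the derivative of $\ln\Phi$ along a holomorphic vector field extends holomorphically, then it vanishes at critical points.

\begin{lemma}\label{bounded}
Near separating data $(z,\bL)$, the critical points are uniformly bounded, and hence finite in number. On the set of separating data with all $\La_s$ non-resonant, the cycle $\Crit(\bL)$ depends continuously on $(z,\bL)$.
\end{lemma}

\begin{proof}
Suppose that the data converge and that, along a sequence of critical points, the roots in a set $I$ of weight $\gamma>0$ tend to infinity while the others stay bounded. The function $\sum_{a\in I}t_a\partial_{t_a}\ln\Phi$ is holomorphic near these points, so it vanishes at them. Its limit is $-(\La_\infty+\rho,\gamma)-(\gamma,\gamma)/2$, which is non-zero. This proves boundedness. A bounded affine variety is finite.

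Let $I$ be the set of roots of a tuple $y$ equal to $z_s$, and $\gamma$ its weight. The function $\sum_{a\in I}(t_a-z_s)\partial_{t_a}\ln\Phi$ is holomorphic near $(y,z,\bL)$, with value $(\gamma,\gamma)/2-(\La_s+\rho,\gamma)$. So a limit of critical points has no root at a non-resonant marked point.

Away from the marked points, a change of $(z,\bL)$ translates $\Gamma$ by the differential of a holomorphic function. Continuity follows from conservation of intersection numbers.
\end{proof}

\subsection{Specialization of weights}
For $\La'_s\leq\La_s$, we understand $\Crit(\bL')$ with the same $z$ and the same $\La_\infty$. It lives in $\PP_{\beta'}$, where $\beta'=\beta-\sum_s(\La_s-\La_s')$. These data are again separating. Let $\iota:\PP_{\beta'}\to\PP_\beta$ be the affine embedding which adds roots of weight $\La_s-\La_s'$ at each $z_s$.

\begin{proposition}\label{special}
Take separating data, and replace every $\La_s$ by $\La_s+\ep\kappa$, keeping $\beta$. As $\ep\to0$, the cycle of critical points tends to
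$$
\sum_{\bL'}\ \prod_sa(\La_s,\La_s')\ \iota_*\Crit(\bL').
$$
\end{proposition}

\begin{proof}
Let $\boldsymbol\Gamma\subset T^*\PP_\beta\times\C$ be the closure of the family of graphs. Take a component of its fiber at $\ep=0$, and a general point $y$ in the projection of that component. Let $\gamma_s$ be the weight of the roots of $y$ at $z_s$, and put $\La'_s=\La_s-\gamma_s$. Near $y$ we have $\PP_\beta=\prod_s\PP_{\gamma_s}\times\PP_{\beta'}$ and
$$
\ln\Phi=\sum_s\ln\Phi_s+\ln\Phi'+\psi.
$$
Here $\Phi_s$ is the one-point master function of Section \ref{falling}, centered at $z_s$. The factor $\Phi'$ is the mutual interaction of the remaining roots, and does not depend on $\ep$. The function $\psi$ is holomorphic in $(y,\ep)$.

After translation by $-d\psi$, the family $\boldsymbol\Gamma$ is therefore the fiber product over the $\ep$-line of the families $\boldsymbol\Gamma_{\La_s,\gamma_s}$ and of the closure $\Gamma'$ of the graph of $d\ln\Phi'$. All factors are flat over the line, so the special cycle is the product of the special cycles.

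By the choice of $y$, our component is the translate of $\prod_sT_o^*\PP_{\gamma_s}\times\Gamma'$. By Theorem \ref{local}, for any $\gamma_1,\dots,\gamma_n$ this variety has multiplicity $\prod_sa(\La_s,\La_s')$. Globally it is the preimage of the variety $\Gamma$ of the data $\bL'$ under the bundle map $\iota^*T^*\PP_\beta\to T^*\PP_{\beta'}$. So its intersection with the zero section is $\iota_*\Crit(\bL')$.

By Lemma \ref{bounded}, no critical point escapes to infinity. The claim follows from conservation of intersection numbers.
\end{proof}

\subsection{Proof of part (i)}
The separating data with non-resonant weights form a connected set. By Lemma \ref{bounded}, the degree of $\Crit(\bL)$ has a constant value $N_n(\beta)$ on it. Put $N_n=\sum_\beta N_n(\beta)e^{-\beta}$.

The weights $\La_s+\ep\kappa$ are non-resonant for small $\ep\neq0$. So for all separating data, Proposition \ref{special} gives
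$$
N_n(\beta)=\sum_{\bL'}\ \prod_sa(\La_s,\La'_s)\ \deg\Crit(\bL').
$$
The left side is the coefficient of $e^{\La_\infty}$ in $N_n\prod_s(\mathcal R\ch M_{\La_s})$. Inverting by \eqref{triang}, we obtain
\begin{equation}\label{deg}
\deg\Crit(\bL)=\text{the coefficient of }e^{\La_\infty}\text{ in }\ N_n\,\mathcal R^n\prod_s\ch E_{\La_s}.
\end{equation}

It remains to find $N_n$. For $n=1$ and $\beta>0$, the function $\sum_a(t_a-z_1)\partial_{t_a}\ln\Phi$ is a non-zero constant. So $N_1=1$.

Now take $n$ generic weights and add a point of weight zero. This does not change $\Gamma$. The Schubert variety of the zero weight is the whole flag variety, so $\ch E_0=1$. Then \eqref{deg} gives $N_n=\mathcal R\,N_{n+1}$. Hence $N_n=\mathcal R^{1-n}$, and part (i) follows.

\subsection{Proof of part (ii)}
Let $\La_1,\dots,\La_d$ be the weights that vary. We may assume them non-resonant. Then all critical points lie in the open set $\PP'$ where $y_i(z_s)\neq0$ for all $i$ and all $s\leq d$. Let $\Gamma^0$ be the variety $\Gamma$ for $\La_1=\dots=\La_d=0$. The critical points are the intersections of $\Gamma^0$ with the section
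$$
\sum_{s\leq d}\sum_i(\La_s,\al_i)\ d\ln y_i(z_s)
$$
of $T^*\PP'$. Since $d\geq k_i$, the values $y_i(z_s)$ include affine coordinates on $\PP_\beta$. So these sections define a surjective map of vector bundles $\PP'\times(\h^*)^d\to T^*\PP'$.

The part of $\Gamma^0$ outside $T^*\PP^\circ_\beta$ has dimension less than $k$. By the Bertini--Sard theorem, a general section misses this part and is transversal to the rest. \hfill$\square$

\section{Applications to the Gaudin Model}

\subsection{Bethe vectors}
Put $V=L_{\La_1}\otimes\dots\otimes L_{\La_n}$. The Bethe vector of an ordinary critical point is the value at that point of the canonical weight function of \cite{SV}.

\begin{theorem}[\cite{RV, V1}]\label{known}
The Bethe vector lies in $\Sing V[\La_\infty]$, and $K_s$ acts on it by the scalar $\partial_{z_s}\ln\Phi$. The Bethe vectors of distinct non-degenerate ordinary critical points are linearly independent.
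\end{theorem}

For any $y\in\PP_\beta$, let $\gamma_s$ be the weight of the set $I_s$ of roots equal to $z_s$. Define $\lambda(y)\in\C^n$ by
$$
\lambda_s(y)=\sum_{j\neq s}\frac{(\La_s-\gamma_s,\La_j)}{z_s-z_j}
-\sum_{a\notin I_s}\frac{(\La_s-\gamma_s,\al_{c(a)})}{z_s-t_a}.
$$
On $\PP_\beta^\circ$ this is $\partial_{z_s}\ln\Phi$. The map $\lambda$ for the data $\bL'$ equals $\lambda\circ\iota$.

The map $\lambda$ is continuous along convergent sequences of critical points and data. Indeed, near a limit $y$, the function $(\partial_{z_s}+\sum_{a\in I_s}\partial_{t_a})\ln\Phi$ is holomorphic, with value $\lambda_s(y)$. Form the analogous function for a nearby critical point. The two differ by the derivative of $\ln\Phi$ along a holomorphic vector field on $\PP_\beta$, so they agree at that critical point.

\subsection{The spectrum}
By the {\it spectrum} we mean the zero-cycle in $\C^n$ of joint eigenvalues of $K_1,\dots,K_n$, counted with the dimensions of the generalized eigenspaces.

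\begin{theorem}\label{spectrum}
For any distinct $z_1,\dots,z_n$ and any separating data, the spectrum on $\Sing V[\La_\infty]$ is
$$
\sum_{\bL'}\ \prod_sm(\La_s,\La_s')\ \lambda_*\Crit(\bL').
$$
\end{theorem}

\begin{proof}
Let $V_s$ be modules in the category $\mathcal O$ with all weights $\leq\La_s$. In $\otimes V_s$, take the generalized eigenspace of the Casimir operator for its value on $M_{\La_\infty}$. This is a submodule. By separation it has no maximal weight above $\La_\infty$, and hence no weight above $\La_\infty$. So its subspace of weight $\La_\infty$ is $\Sing(\otimes V_s)[\La_\infty]$.

It follows that this space is exact in each $V_s$. Its spectrum $\Spec(V_1,\dots,V_n)$ is therefore additive in each class $[V_s]$. For Verma modules, the space depends continuously on separating highest weights. A Verma filtration of the tensor product shows that its dimension is the coefficient of $e^{-\beta}$ in $\mathcal R^{1-n}$, which is $N_n(\beta)$.

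Adding trivial factors, we may assume that $n\geq\max k_i$. For generic weights, Theorems \ref{main} and \ref{known} then show that the Bethe vectors form a basis. So
$$
\Spec(M_{\La_1},\dots,M_{\La_n})=\lambda_*\Crit(\bL).
$$
By Lemma \ref{bounded}, this extends to all separating data with non-resonant weights. For arbitrary separating data, Proposition \ref{special} now gives
$$
\Spec(M_{\La_1},\dots,M_{\La_n})=\sum_{\bL'}\ \prod_sa(\La_s,\La_s')\ \lambda_*\Crit(\bL').
$$
By the first relation in \eqref{triang}, $\Spec(E_{\La_1},\dots,E_{\La_n})=\lambda_*\Crit(\bL)$. The second relation gives the theorem.
\end{proof}

\subsection{Completeness}

\begin{corollary}\label{complete}
Let $z_1,\dots,z_n$ be any distinct points.
\begin{enumerate}
\item[(i)] Suppose that at least $\max k_i$ weights are generic, as in part (ii) of Theorem \ref{main}, and that the others are microlocally irreducible. Then the Bethe vectors form a basis of $\Sing V[\La_\infty]$.
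\item[(ii)] Suppose that $m(\La_1,\La')>0$ for some $\La'\neq\La_1$. Put $\beta=\La_1-\La'$, and take any $\La_2,\dots,\La_n$ for which the data are separating. Then the span of the Bethe vectors has codimension at least $m(\La_1,\La')$ in $\Sing V[\La_\infty]$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) we may take the data separating and the generic weights non-resonant. If $m(\La,\La')\neq0$, then $\La+\rho$ and $\La'+\rho$ have the same square. So only $\bL'=\bL$ contributes in Theorem \ref{spectrum}, and the dimension is $\deg\Crit(\bL)$. Apply Theorems \ref{main} and \ref{known}.

In (ii) all terms of Theorem \ref{spectrum} are effective. The tuple $(\La',\La_2,\dots,\La_n)$ has $\beta'=0$ and one critical point. So the dimension is at least $\deg\Crit(\bL)+m(\La_1,\La')$.
\end{proof}

\begin{corollary}
Let $\g=sl_N$. If $N\leq7$, then the Bethe vectors form a basis whenever at least $\max k_i$ weights are generic, whatever the other weights are. If $N\geq8$, then this is false.
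\end{corollary}

\begin{proof}
By \cite{KS}, the intersection cohomology complexes of all Schubert varieties of $SL_N$ have irreducible characteristic cycles if $N\leq7$, but not if $N\geq8$. For non-integral weights, $\mathcal B$ is a product of smaller flag varieties of type $A$. Apply Corollary \ref{complete}.
\end{proof}

\subsection{Examples of rank two}
Let $\g$ be of type $B_2$ or $G_2$, with $\al_1$ long. Put $l=2$ or $l=3$, respectively. Take $\sigma=-\rho$ and $w=s_1s_2s_1$. Then $X_w$ is a $\mathbb P^1$-bundle over the cone over a rational normal curve of degree $l$. The fiber over the vertex is $X_{s_1}$.

The Euler obstruction at the vertex is the Euler characteristic of the curve minus a general hyperplane section, which is $2-l$. All Kazhdan--Lusztig polynomials $P_{v,w}$, $v\leq w$, equal $1$. Hence
$$
[L_{\La_w}]=E_{\La_w}+(l-1)\,E_{\La_{s_1}}.
$$

For $\g=so_5$ we get $\La_w=-\al_2$ and $\La_w-\La_{s_1}=2\al_1+3\al_2$. Take this $\beta$, and take $n=2$, $\La_1=-\al_2$ and generic $\La_2$. The space of singular vectors has dimension $3$, while the master function has $2$ critical points, counted with multiplicity.

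For $G_2$, take $\La_1=\La_w$ and $\beta=\La_w-\La_{s_1}$. The extra eigenvalue now has multiplicity at least two. So for all separating data and all $z$, the spectrum of the Gaudin Hamiltonians is not simple.

\end{document}
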